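\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\title[Calder\'on's problem for isotropic systems]{Calder\'on's problem for isotropic elliptic systems and generalized elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth isotropic elliptic systems in three dimensions, of any even order and acting on tensor fields of any type. We prove that they have the strong unique continuation property. We also prove that the Cauchy data, together with the Taylor series of the coefficients at the boundary, determine the operator up to multiplication by matrix functions commuting with rotations. For micropolar (Cosserat) and strain gradient elasticity we deduce that all moduli are uniquely determined, with no smallness condition and no prior knowledge at the boundary.
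\end{abstract}
\maketitle

\section{Introduction}

This paper solves the uniqueness question in Calder\'on's problem \cite{C} for general isotropic elliptic systems in $\R^3$ with smooth coefficients. Isotropy means that the energy density, frozen at any point, is invariant under rotations. The principal symbol of such a system is usually not scalar. Its complex characteristics have high multiplicity, with a Jordan structure that may change from point to point. We deal with this by counting derivatives according to their order \emph{plus their spin}. This count turns every isotropic system into a larger system whose principal part is the Laplacian. Carleman estimates with linear weights then show that two systems with the same Cauchy data are intertwined by a differential operator, and the same count shows that this operator has order zero.

So far the isotropic problem has been studied one equation at a time. Sylvester and Uhlmann \cite{SU} proved uniqueness for the conductivity equation. The Maxwell system was treated in \cite{OPS}, \cite{OS} and the Stokes system in \cite{HLW}. For lower order perturbations of a known scalar principal part see \cite{E} for the Laplacian on vector functions and \cite{KLU} for its powers. For the Lam\'e system, Nakamura and Uhlmann \cite{NU} and Eskin and Ralston \cite{ER} needed a nearly constant shear modulus. That restriction was removed only recently in \cite{O1}; see also \cite{DD}, and \cite{DDDZ} for nonzero frequency and rough coefficients. These proofs compute the amplitudes of complex geometrical optics solutions for the equation at hand.

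Classical elasticity does not describe the size effects and chirality seen in bone, foams and mechanical metamaterials. The standard models for them are the micropolar, micromorphic and strain gradient continua \cite{Er}, \cite{LB}, \cite{Mi}. Identification of their moduli has a large applied literature, reviewed in \cite{FPF}. To our knowledge it has not been known, for any of these models, whether boundary measurements determine general variable moduli.

Our main result, Theorem~\ref{main}, covers all of these models and identifies the exact obstruction to uniqueness. Theorems~\ref{micro} and~\ref{grad} show that the obstruction is absent for the nine moduli of a chiral micropolar body and the seven moduli of a strain gradient body. We also obtain strong unique continuation for the whole class. This was known for particular isotropic equations, such as the Lam\'e system \cite{AM} and the plane nanoplate equation \cite{MRSV}.

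Several ingredients come from earlier work. Adjoining unknowns to reach a Laplace type system goes back to Weck \cite{W} for elasticity and was used by Ola and Somersalo \cite{OS} for Maxwell's equations. As in \cite{O1}, we compare two media by gluing their solutions across the boundary. The idea of continuing the kernel of this comparison map towards the diagonal comes from the solution of the anisotropic Calder\'on problem \cite{O2}, see also \cite{CFKU}. Proposition~\ref{diffop} is an elementary full data version of that idea and uses no result of those papers.

Section 2 contains the definitions and the statements. Section 3 gives the reduction to a Laplace type system and proves unique continuation. The main theorem is proved in Section 4, and the two applications in Section 5.

\section{Preliminaries and main results}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. Let $\pi$ be a finite dimensional real orthogonal representation of $SO(3)$ and $V$ its complexification. Dot products are complex bilinear, and $^t$ denotes the corresponding transpose. All coefficients are $C^\infty$.

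\subsection{Isotropic systems}

Let $m\ge2$ be even. For $V$-valued functions on $\R^3$ consider the form and the operator
\begin{equation}\label{form}
\cA(u,v)=\sum_{|\alpha|,|\beta|\le m/2}\partial^\alpha v\cdot A_{\alpha\beta}(x)\partial^\beta u,\qquad
Lu=\sum(-1)^{|\alpha|}\partial^\alpha(A_{\alpha\beta}\partial^\beta u),
\end{equation}
where $A_{\alpha\beta}(x)\in\End V$. Put $A(x;\eta,\xi)=\sum A_{\alpha\beta}(x)\eta^\alpha\xi^\beta$. We call $\cA$ and $L$ \emph{isotropic} if
\[
A(x;R\eta,R\xi)=\pi(R)A(x;\eta,\xi)\pi(R)^{-1}\quad\text{for all }x\in\R^3,\ R\in SO(3).
\]
This places no restriction on the dependence on $x$, and invariance under reflections is not required. We call them \emph{elliptic} if the principal symbol $\sigma(x,\xi)$ of order $m$ is invertible for real $\xi\ne0$. Both properties pass to $L^t$.

\begin{theorem}\label{ucp}
Let $L$ be isotropic and elliptic. If $Lu=0$ in a connected open set and $u$ vanishes to infinite order at one of its points, then $u=0$.
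\end{theorem}

If $u\in H^{m/2}(\Omega)$ solves $Lu=0$, the functional $Nu:v\mapsto\int_\Omega\cA(u,v)$ on $H^{m/2}(\Omega)$ depends only on the boundary traces of $v$. It represents the generalized tractions. The Cauchy data set is
\[
\cC(\cA)=\big\{\big((\partial_\nu^iu|_{\partial\Omega})_{0\le i<m/2},\,Nu\big):\ u\in H^{m/2}(\Omega),\ Lu=0\big\}.
\]
Let $G$ be the group of invertible elements of $\End V$ that commute with $\pi$.

\begin{theorem}\label{main}
Let $\cA_1,\cA_2$ be isotropic elliptic forms of order $m$ on $V$-valued functions, which coincide outside $\Omega$. Then $\cC(\cA_1)=\cC(\cA_2)$ if and only if there are smooth maps $g,h:\R^3\to G$, equal to $I$ outside $\Omega$, such that
\begin{equation}\label{gauge}
L_2\,g=h\,L_1 .
\end{equation}
If in addition $L_1^t=L_1$ and $L_2^t=L_2$, then $h=(g^t)^{-1}$.
\end{theorem}

Strong ellipticity is a convex condition. Hence two strongly elliptic isotropic forms on $\overline\Omega$ with the same Taylor series at $\partial\Omega$ have extensions as in the theorem. The gauge in \eqref{gauge} cannot be dropped, since it already occurs for $-\nabla\cdot\gamma\nabla+q$ \cite{AL}. Examples covered by the theorem include time-harmonic thermoelasticity, where $V=\C^3\oplus\C$, and Mindlin's micromorphic model with eighteen moduli, where $V=\C^3\oplus\C^{3\times3}$.

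\subsection{Micropolar elasticity}

The unknown $U=(u,\varphi)$ consists of a displacement and a microrotation. We write $U_j=(u_j,\varphi_j)^t\in\C^2$, so that $V=\C^2\otimes\C^3$. With summation over repeated indices, put
\[
\Gamma_{ij}=(\partial_iu_j-\epsilon_{ijk}\varphi_k,\ \partial_i\varphi_j)^t,
\]
and define $\Gamma'_{ij}$ in the same way from $U'$. At frequency $\omega\ge0$ the form is
\begin{equation}\label{cosserat}
\cA(U,U')=\Gamma'_{ii}\cdot a\Gamma_{jj}+\Gamma'_{ij}\cdot b\Gamma_{ij}+\Gamma'_{ij}\cdot c\Gamma_{ji}-\omega^2U'_j\cdot\rho U_j .
\end{equation}
Here $a,b,c$ are real symmetric $2\times2$ matrix functions. Their entries are the nine moduli of a chiral (hemitropic) body \cite{LB}, and the usual Cosserat body corresponds to diagonal $a,b,c$. The real diagonal matrix $\rho$ contains the density and the microinertia. The principal part of $L$ is $-b\Delta-(a+c)\nabla\dv$. We assume
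\begin{equation}\label{pos1}
b>0,\qquad a+b+c>0\quad\text{on }\overline\Omega,
\end{equation}
which follows from positivity of the stored energy.

\begin{theorem}\label{micro}
Let two forms \eqref{cosserat} on $\overline\Omega$ satisfy \eqref{pos1} and have the same Cauchy data at one frequency $\omega\ge0$. Assume one of the following:
\begin{itemize}
\item[(i)] $\omega=0$ or $\rho_1=\rho_2$;
\item[(ii)] $\det(a_2+c_2)\ne0$ on $\overline\Omega$.
\end{itemize}
Then $a_1=a_2$, $b_1=b_2$, $c_1=c_2$ and $\omega^2\rho_1=\omega^2\rho_2$ in $\Omega$.
\end{theorem}

Thus static data always determine the nine moduli. Under (ii), one nonzero frequency determines all eleven coefficients. In the diagonal case, (ii) says that longitudinal and transverse short waves have different speeds in each of the two fields.

\subsection{Strain gradient elasticity}

Here $V=\C^3$ and $m=4$. Mindlin's isotropic energy \cite{Mi} leads to
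\begin{align}\label{mindlin}
\cA(u,v)={}&a_1\partial_{ij}u_k\,\partial_{ij}v_k+a_2\Delta u\cdot\Delta v+a_3\nabla\dv u\cdot\nabla\dv v\notag\\
&+a_4\partial_{ij}u_k\,\partial_{ik}v_j+a_5(\Delta u\cdot\nabla\dv v+\nabla\dv u\cdot\Delta v)\\
&+\lambda\dv u\dv v+\mu(\partial_iu_j+\partial_ju_i)\partial_iv_j-\omega^2\rho\,u\cdot v,\notag
\end{align}
with real scalar coefficients. The principal part of $L$ is $b\Delta^2+d\Delta\nabla\dv$, where $b=a_1+a_2$ and $d=a_3+a_4+2a_5$. We assume
\begin{equation}\label{pos2}
b>0,\qquad b+d>0\quad\text{on }\overline\Omega.
\end{equation}

\begin{theorem}\label{grad}
Let two forms \eqref{mindlin} on $\overline\Omega$ satisfy \eqref{pos2} and have the same Cauchy data at one frequency $\omega\ge0$. If $\omega>0$, assume that they have the same density $\rho$. Then their moduli $a_1,\dots,a_5,\lambda,\mu$ coincide in $\Omega$.
\end{theorem}

\section{Unique continuation for isotropic systems}

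Throughout this section $L$ is isotropic and elliptic. The symbol of an operator is obtained by putting the coefficients on the left and replacing $\partial$ by $\xi$.

\subsection{Order plus spin}

The ring $\cH=\C[\xi]/(\xi\cdot\xi)$ is an integral domain. Its part $\cH_j$ of degree $j$ is the irreducible representation of $SO(3)$ of spin $j$. We use the classical decompositions
\begin{equation}\label{CG}
\C[\xi]_n\cong\cH_n\oplus\cH_{n-2}\oplus\cdots,\qquad
\cH_i\otimes\cH_k\cong\bigoplus_{|i-k|\le j\le i+k}\cH_j .
\end{equation}
Let $z=\xi_1+i\xi_2$. We choose the raising operator $\mathsf e\in\mathfrak{so}(3,\C)$ so that $\mathsf ez=0$ and $\mathsf e\xi_3=z$. Highest weight vectors are taken with respect to this choice.

Let $\cP=\C[\xi]\otimes V^*$ and $\cQ=\C[\xi]\otimes\End V$ be the spaces of row and matrix polynomials. Rotations act on them by
\[
(R\cdot p)(\xi)=p(R^{-1}\xi)\pi(R)^{-1},\qquad (R\cdot q)(\xi)=\pi(R)q(R^{-1}\xi)\pi(R)^{-1}.
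\]
The product $\cP\times\cQ\to\cP$ is equivariant. Write $\cP=\bigoplus\cP_{n,j}$, where $\cP_{n,j}$ is the isotypic component of spin $j$ in degree $n$, and decompose $\cQ$ likewise. The \emph{weight} $\wt$ of a polynomial is the largest value of $n+j$ among its nonzero components. The weight of a differential operator is the maximum over $x$ of the weight of its full symbol.

Let $\cD$ be the space of differential operators from $V$-valued to scalar functions, and $\cD_w$ the subspace of operators of weight at most $w$. For a vector field $u$, for example, $u$ and $\dv u$ have weight $1$, $\curl u$ has weight $2$, and the trace-free symmetric gradient has weight $3$.

By \eqref{CG}, weight is subadditive under products, and multiplication by $\xi_i$ or by $\xi\cdot\xi$ raises it by at most two. A derivative in $\xi$ lowers the degree by one and raises the spin by at most one, so it does not raise the weight. Neither does a derivative in $x$. By the Leibniz formula, for $P\in\cD$ and any matrix differential operator $T$,
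\begin{equation}\label{leib}
\wt(PT)\le\wt P+\wt T,\qquad \partial_i\cD_w\subset\cD_{w+2},\qquad\Delta\cD_w\subset\cD_{w+2}.
\end{equation}

\begin{lemma}\label{weight}
We have $\wt L\le m$. The symbol $\sigma(x,\cdot)$ is invariant, and $\det\sigma$ is a power of $\xi\cdot\xi$ times a nowhere vanishing function of $x$.
\end{lemma}
\begin{proof}
The full symbol of $L$ is
\[
\sum_\gamma\frac1{\gamma!}\,\partial_\eta^\gamma\big[\partial_x^\gamma A(x;-\eta,\xi)\big]\Big|_{\eta=\xi}.
\]
The polynomial in brackets is invariant and has degree at most $m$. So the term with index $\gamma$ has degree at most $m-|\gamma|$ and spins at most $|\gamma|$. This gives $\wt L\le m$, and therefore $\sigma$ has spin $0$. Finally, $\det\sigma$ is a nonzero homogeneous invariant polynomial.
\end{proof}

It follows that $p\mapsto p\sigma(x,\cdot)$ maps $\cP_{n-m,j}$ injectively into $\cP_{n,j}$. Fix a Hermitian product on each $\cP_{n,j}$, and let $E_{n,j}(x)$ be the orthogonal complement of the image. These spaces form a smooth vector bundle $E_{n,j}$. We say that $P\in\cD$ is \emph{reduced} if its symbol lies in $\bigoplus E_{n,j}(x)$ for every $x$.

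\begin{lemma}\label{normal}
Every $P\in\cD$ has a unique decomposition $P=P^\flat+QL$ with $P^\flat$ reduced and $Q\in\cD$. The map $P\mapsto P^\flat$ is linear over $C^\infty$ and raises neither order nor weight. If $P$ has order at most $n$, the degree $n$ part of the symbol of $P^\flat$ is the projection of that of $P$ onto $\bigoplus_jE_{n,j}$.
\end{lemma}
\begin{proof}
Write each component of the principal symbol of $P$ as $p+q\sigma$, with $p\in E_{n,j}$ and $q\in\cP_{n-m,j}$ smooth in $x$. The operator $p(x,\partial)+q(x,\partial)L$ has weight at most $n+j$ by \eqref{leib} and Lemma~\ref{weight}. Subtracting these operators from $P$ lowers the order, and we continue by induction. For uniqueness, a nonzero operator $QL$ has principal symbol $q\sigma\not\equiv0$, so it is not reduced. Linearity over $C^\infty$ follows from uniqueness.
\end{proof}

Let $s$ be the largest spin occurring in $V$, and put $w_0=m+3s+4$.

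\begin{lemma}\label{algebra}
Let $n+j\ge w_0$ and $E_{n,j}\ne0$. Then:
\begin{itemize}
\item[(a)] $\cP_{n,j}\subset\sum_i\xi_i\cP_{n-1,j-1}$;
\item[(b)] if $0\ne\eta\in\C^3$ and $0\ne p\in E_{n,j}(x)$, then the spin $j+1$ component of $(\eta\cdot\xi)p$ has nonzero projection onto $E_{n+1,j+1}(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Spin $j$ does not occur in $\cH_i\otimes V^*$ when $i>j+s$. If $n-m\ge j+s$, then \eqref{CG} and the evenness of $m$ give $\dim\cP_{n,j}=\dim\cP_{n-m,j}$, so that $E_{n,j}=0$. Hence $n-j<m+s$. Together with $n+j\ge w_0$ this yields $j>s$.

Let $M_{n',j'}$ be the space of highest weight vectors in $\cP_{n',j'}$. Suppose that $j'\ge s$. By \eqref{CG}, a summand of spin $k$ in $V^*$ contributes to $\dim M_{n',j'}$ the number of integers $i$ with
\[
i\le n',\qquad i\equiv n'\pmod 2,\qquad |i-j'|\le k .
\]
This number depends only on $n'-j'$. Multiplication by $z$ is injective, so
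\begin{equation}\label{zbij}
z:M_{n',j'}\to M_{n'+1,j'+1}\quad\text{is bijective for }j'\ge s,\ n'\in\mathbb Z.
\end{equation}
The right side of (a) is rotation invariant and contains $zM_{n-1,j-1}=M_{n,j}$. This proves (a).

For (b), identify $\cP_{n,j}$ equivariantly with $\cH_j\otimes M_{n,j}$, so that $z^j\otimes q$ corresponds to $q$. The spin $j+1$ component of $(\eta\cdot\xi)(f\otimes q)$ is then $((\eta\cdot\xi)f)\otimes zq$. Indeed, for fixed $q$ both expressions are equivariant maps $\cH_1\otimes\cH_j\to\cP_{n+1,j+1}$, and they agree on $z\otimes z^j$. Multiplication by $\sigma$ acts only on the second factor. So, modulo multiples of $\sigma$, the map in (b) is the tensor product of
\[
\eta\cdot\xi:\cH_j\to\cH_{j+1}\quad\text{and}\quad z:\frac{M_{n,j}}{M_{n-m,j}\,\sigma}\to\frac{M_{n+1,j+1}}{M_{n+1-m,j+1}\,\sigma}.
\]
The first map is injective because $\cH$ is a domain. The second is bijective by \eqref{zbij}.
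\end{proof}

\subsection{Reduction to a Laplace type system}

Let $X_w$ be the column of operators $p(\partial)$, where $p$ runs through a basis of $\bigoplus_{n+j\le w}\cP_{n,j}$. For $w\ge w_0$, all derivatives of $u$ of order at most two are linear combinations of the entries of $X_wu$.

\begin{proposition}\label{prolong}
For $w\ge w_0$ there are smooth matrix functions $B_0,\dots,B_3$ and a differential operator $Q$ such that
\begin{equation}\label{laplace}
\Delta X_w=\sum_{i=1}^3B_i\partial_iX_w+B_0X_w+QL .
\end{equation}
\end{proposition}
\begin{proof}
Each entry $P$ of $\Delta X_w$ has weight at most $w+2$, and so does $P^\flat$. The components of $P^\flat$ of weight at most $w$ are combinations of the entries of $X_w$ with smooth coefficients. By Lemma~\ref{algebra}(a), those of weight $w+1$ or $w+2$ are such combinations of the entries of the $\partial_iX_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ucp}]
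By ellipticity $u$ is smooth. The vector function $Y=X_{w_0}u$ vanishes to infinite order at the given point, and \eqref{laplace} gives $|\Delta Y|\le C(|Y|+|\nabla Y|)$ on compact subsets. By Aronszajn's theorem \cite{A}, a function with these two properties vanishes on a connected open set. Hence $u=0$.
\end{proof}

The reduction also gives a Carleman estimate. What matters later is that its constant is polynomial in the large parameter.

\begin{proposition}\label{carleman}
Let $B$ be a ball. There are $C,N,\tau_0$ such that
\begin{equation}\label{carl}
\|e^{\tau\phi}u\|_{L^\infty}\le C\tau^{N+2}\|e^{\tau\phi}Lu\|_{H^N}
\end{equation}
for all $\tau\ge\tau_0$, all real affine $\phi$ with $|\nabla\phi|=1$, and all $u\in H^{N+m}(\R^3)$ supported in $\overline B$.
\end{proposition}
\begin{proof}
Enlarging $B$, we may assume by density that $u\in C_c^\infty(B)$. We may also take $\phi=x_1$. We use the standard convexified weight $\psi=\tau x_1+\lambda x_1^2/2$, as in \cite{ST}. Write $e^\psi\Delta e^{-\psi}=P_++P_-$, where $P_+=\Delta+\psi'^2$ is symmetric and $P_-=-2\psi'\partial_1-\lambda$ is antisymmetric. Since $[P_+,P_-]=4\lambda(\psi'^2-\partial_1^2)$, we have in $L^2$
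\begin{gather*}
\|(P_++P_-)v\|^2\ge\|P_+v\|^2+4\lambda\|\psi'v\|^2,\\
\|\nabla v\|^2\le\|\psi'v\|^2+\|P_+v\|\,\|v\|.
\end{gather*}
For $\tau\ge\tau_0(\lambda)$ and $Y\in C_c^\infty(B)$ it follows that
\[
\sqrt\lambda\,\big(\tau\|e^\psi Y\|+\|e^\psi\nabla Y\|\big)\le C\|e^\psi\Delta Y\|,
\]
with $C$ independent of $\lambda$. Take $Y=X_{w_0}u$ and use \eqref{laplace}. For a fixed large $\lambda$ the terms containing $B_0,\dots,B_3$ are absorbed by the left side. Thus
\[
\sum_{|\alpha|\le2}\|e^{\tau\phi}\partial^\alpha u\|\le C\|e^{\tau\phi}QLu\| .
\]
The embedding $H^2\subset L^\infty$ gives \eqref{carl}, with $N$ the order of $Q$.
\end{proof}

\section{Uniqueness for isotropic systems}

We now prove Theorem~\ref{main}. Let $\cS(L)$ be the space of smooth solutions of $Lu=0$ on $\R^3$. We use the following theorem of Malgrange \cite[Chapter III]{Ma}: if $L$ is an elliptic system with smooth coefficients on $\R^3$ and $L^t$ has the unique continuation property, then $L$ maps $C^\infty(\R^3)$ onto itself. By Theorem~\ref{ucp} it applies to every isotropic elliptic $L$.

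\begin{lemma}\label{dual}
Let $f$ be a compactly supported distribution that annihilates $\cS(L)$. Then $f=L^tK$ for a unique compactly supported distribution $K$. It vanishes on the unbounded component of $\R^3\setminus\supp f$.
\end{lemma}
\begin{proof}
Define $\langle K,Lu\rangle=\langle f,u\rangle$. By Malgrange's theorem and the open mapping theorem, $K$ is a continuous functional on $C^\infty(\R^3)$. The other two assertions follow from Theorem~\ref{ucp} for $L^t$.
\end{proof}

\subsection{The transfer of solutions}

Assume that $\cA_1=\cA_2$ outside $\Omega$ and $\cC(\cA_1)=\cC(\cA_2)$. For the rest of this section $\sigma$, $E_{n,j}$, $^\flat$ and the word ``reduced'' refer to $L_1$.

Let $u\in\cS(L_1)$. There is a solution of the second system in $\Omega$ with the same Cauchy data as $u$. Extend it by $u$ outside $\Omega$ and call the result $Tu$. The traces agree, so $Tu\in H^{m/2}_{loc}$. The tractions agree, so $\int\cA_2(Tu,v)=\int\cA_1(u,v)=0$ for all test functions $v$. By elliptic regularity $Tu\in\cS(L_2)$. By Theorem~\ref{ucp} it is the only element of $\cS(L_2)$ that equals $u$ outside $\Omega$. Hence $T$ is linear. It is bijective, since the two systems can be interchanged.

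\begin{lemma}\label{jet}
There is an integer $n_0$ such that, for every $x_0\in\R^3$, the value $Tu(x_0)$ depends only on the derivatives of $u$ of order at most $n_0$ at $x_0$.
\end{lemma}
\begin{proof}
We may assume that $x_0\in\overline\Omega$. Fix a ball $B\supset\overline\Omega$, and take $N,\tau_0$ so that \eqref{carl} holds for both $L_2$ and $L_1^t$. The exponents $\kappa_i$ below do not depend on $x_0$. Let $\ell(u)$ be a component of $(Tu-u)(x_0)$, and let $\phi$ be one of the six functions $\pm(x-x_0)_i$.

\emph{Step 1.} The function $Tu-u$ is supported in $\overline\Omega$, and $L_2(Tu-u)=(L_1-L_2)u$. Estimate \eqref{carl} with $-\phi$ in place of $\phi$ gives
\[
|\ell(u)|\le C\tau^{\kappa_1}\|e^{-\tau\phi}u\|_{H^{N+m}(\Omega)}.
\]
For $y\in\overline\Omega$, the function $x\mapsto(e^{-\tau\phi}u)(y+x/\tau)$ solves an elliptic system in the unit ball. Its ellipticity constant and the bounds on all derivatives of its coefficients are uniform in $y$ and $\tau\ge1$. By interior estimates, each derivative of this function at $0$ is bounded by a constant times its $H^{-N}$ norm on the unit ball. Scaling back, and increasing $\tau_0$ if necessary, we get
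\[
|\ell(u)|\le C\tau^{\kappa_2}\|e^{-\tau\phi}u\|_{H^{-N}(B)},\qquad u\in\cS(L_1).
\]
By the Hahn--Banach theorem there are $f_{\phi,\tau}\in H_0^N(B)$, which we extend by zero, such that
\begin{equation}\label{rep}
\ell(u)=\int f_{\phi,\tau}\cdot u\quad\text{on }\cS(L_1),\qquad\|e^{\tau\phi}f_{\phi,\tau}\|_{H^N}\le C\tau^{\kappa_2}.
\end{equation}

\emph{Step 2.} Fix one of these functions and call it $f$. By Lemma~\ref{dual} and elliptic regularity there are $K_{\phi,\tau}\in H^{N+m}$, supported in $\overline B$, with
\[
L_1^tK_{\phi,\tau}=f-f_{\phi,\tau}.
\]
The weights $e^{\tau\phi}$ and $e^{(\tau+1)\phi}$ differ by a fixed smooth factor. So \eqref{rep} and \eqref{carl} for $L_1^t$ yield
\[
|K_{\phi,\tau+1}-K_{\phi,\tau}|\le C\tau^{\kappa_3}e^{-\tau\phi}.
\]
Summing over $\tau=\tau_0,\tau_0+1,\dots$, we see that $K_{\phi,\tau}$ converges locally uniformly in the half-space $\{\phi>0\}$. The limit $K_\phi$ vanishes outside $\overline B$ and satisfies $|K_\phi|\le C\phi^{-\kappa_3-1}$. Also $L_1^tK_\phi=f$ in this half-space, because $f_{\phi,\tau}\to0$ there in $L^2_{loc}$.

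The intersection of two of the six half-spaces is either empty or convex and unbounded. On it, the difference of the two limits solves the homogeneous equation and vanishes outside $\overline B$, so it is zero by Theorem~\ref{ucp}. The $K_\phi$ therefore define one function $K$ on $\R^3\setminus\{x_0\}$, vanishing outside $\overline B$, with
\[
L_1^tK=f\quad\text{in }\R^3\setminus\{x_0\},\qquad|K(x)|\le C|x-x_0|^{-\kappa_3-1}.
\]

\emph{Step 3.} Let $\chi\in C_c^\infty(\R^3)$ equal $1$ near $0$, and put $\chi_r(x)=\chi((x-x_0)/r)$. For $u\in\cS(L_1)$,
\[
\ell(u)=\int f\cdot\chi_ru-\int K\cdot[L_1,\chi_r]u .
\]
Take $n_0\ge\kappa_3+m$. If the derivatives of $u$ up to order $n_0$ vanish at $x_0$, both integrals tend to zero as $r\to0$. Then $\ell(u)=0$, and hence $Tu(x_0)=0$.
\end{proof}

\begin{proposition}\label{diffop}
The map $T$ is given by a differential operator with smooth coefficients and reduced rows, which equals $I$ outside $\Omega$. Moreover $L_2T=SL_1$ for some differential operator $S$.
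\end{proposition}
\begin{proof}
We first claim that
\begin{equation}\label{sep}
p\in\bigoplus E_{n,j}(x_0),\quad p(\partial)u(x_0)=0\ \text{ for all }u\in\cS(L_1)\quad\Longrightarrow\quad p=0 .
\end{equation}
By Lemma~\ref{dual}, the functional $u\mapsto p(\partial)u(x_0)$ equals $L_1^tK$ with $K$ supported at $x_0$. So there is $q\in\cP$ with $p(\partial)u(x_0)=q(\partial)L_1u(x_0)$ for all smooth $u$. If $q\ne0$, the top degree part of $p$ is a nonzero element of $\cP\sigma(x_0,\cdot)$, which is impossible. This proves \eqref{sep}.

Let $E=\bigoplus_{n\le n_0,\,j}E_{n,j}$. Each $u\in\cS(L_1)$ defines a smooth section $Ju$ of $E^*$ by $Ju(x)p=p(\partial)u(x)$. By \eqref{sep}, the map $u\mapsto Ju(x)$ is onto $E^*(x)$. If $Ju(x)=0$, then all derivatives of $u$ up to order $n_0$ vanish at $x$ by Lemma~\ref{normal}, and so $Tu(x)=0$ by Lemma~\ref{jet}. Hence $Tu(x)=\Theta(x)Ju(x)$ for a unique linear map $\Theta(x):E^*(x)\to V$.

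Near any point, finitely many sections $Ju$ form a frame of $E^*$, and the corresponding $Tu$ are smooth. Thus $\Theta$ is smooth. As a section of $E\otimes V$, it is the symbol of an operator with reduced rows. By uniqueness it equals $I$ outside $\Omega$. Finally, each row $P$ of $L_2T$ annihilates $\cS(L_1)$, so $P^\flat=0$ by \eqref{sep}.
\end{proof}

We note that by \eqref{sep} the values $u(x)$ of the solutions $u\in\cS(L_1)$ fill $V$ at each point $x$.

\subsection{The order of the transfer}

The next lemma is a standard fact about systems of finite type, cf.\ \cite{Sm}.

\begin{lemma}\label{finite}
Let a smooth section $\gamma$ of a vector bundle over $\R^3$ solve a homogeneous linear first order system with smooth coefficients. Suppose that the principal symbol is injective at every point for every $\eta\in\C^3\setminus\{0\}$. If $\gamma$ vanishes on a nonempty open set, then $\gamma=0$.
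\end{lemma}
\begin{proof}
Fix a point and a local frame. The maximal minors of the symbol have no common zero other than $\eta=0$. By the Nullstellensatz and Cramer's rule, there is $d$ such that every row of homogeneous polynomials of degree $d$ is a combination of the rows of the symbol, with coefficients of degree $d-1$. This surjectivity persists at nearby points. Differentiating the system $d-1$ times gives $|\nabla^d\gamma|\le C\sum_{i<d}|\nabla^i\gamma|$ near the chosen point. By Gronwall's inequality along segments, the closed set where $\gamma$ vanishes to infinite order is also open.
\end{proof}

\begin{lemma}\label{filtered}
If $w\ge w_0$ and $P\in\cD_w$, then $(PT)^\flat\in\cD_w$.
\end{lemma}
\begin{proof}
Let $k\ge0$ be the least integer such that $(PT)^\flat\in\cD_{w+k}$ for all $w\ge w_0$ and $P\in\cD_w$. It exists by \eqref{leib}. Suppose that $k\ge1$. Fix $w\ge w_0$, and put $w'=w+k$ and $E_{w'}=\bigoplus_{n+j=w'}E_{n,j}$.

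For $P\in\cD_{w'+2}$, let $[P]$ be the part of $P^\flat$ of weight exactly $w'+2$. If $p$ is a section of $E_{w'}$, regarded as an operator, put $\Xi_ip=[\partial_i\circ p]$. For a scalar function $f$ the Leibniz rule gives
\[
\Xi_i(fp)=f\,\Xi_ip,\qquad[\Delta\circ fp]=f[\Delta\circ p]+2\sum_i(\partial_if)\,\Xi_ip .
\]
So each $\Xi_i$ is a bundle map, and $p\mapsto[\Delta\circ p]$ is a first order differential operator with symbol $2\sum\eta_i\Xi_i$.

This symbol is injective for every complex $\eta\ne0$. To see this, let $0\ne p\in E_{w'}(x)$ and let $p_{n,j}$ be its nonzero component of highest degree. By Lemma~\ref{normal}, the degree $n+1$ component of $\sum\eta_i\Xi_ip$ is the projection of $(\eta\cdot\xi)p_{n,j}$ onto $E_{n+1,j+1}(x)$. It is nonzero by Lemma~\ref{algebra}(b).

Now write \eqref{laplace} for $L_2$, compose it with $T$ on the right, and use $L_2T=SL_1$. For the column $Y=(X_wT)^\flat$ we obtain, entry by entry,
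\[
\Delta\circ Y\equiv\sum_iB_i\,\partial_i\circ Y+B_0Y\pmod{\cD L_1}.
\]
Let $\gamma$ be the part of $Y$ of weight $w'$, a column of sections of $E_{w'}$. The rest of $Y$ has weight less than $w'$, so by \eqref{leib} it does not contribute in weight $w'+2$. Therefore
\[
[\Delta\circ\gamma]=\sum_iB_i\,\Xi_i\gamma .
\]
Outside $\overline\Omega$ we have $T=I$, so $\gamma=0$ there because $w'>w$. By Lemma~\ref{finite}, $\gamma=0$ everywhere. The entries of $X_w$ span $\cD_w$ over $C^\infty$, and $w\ge w_0$ was arbitrary. Thus $k-1$ has the property defining $k$, a contradiction.
\end{proof}

\begin{proposition}\label{zero}
The operator $T$ is multiplication by a matrix function that commutes with $\pi$.
\end{proposition}
\begin{proof}
Let $r$ be the order of $T$. Fix $x$, and let $t\in\cQ$ be the degree $r$ part of the symbol of $T$ at $x$. Apply Lemmas~\ref{filtered} and~\ref{normal} to the operators $p(\partial)T$. They show that $t$ has the following property:
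\begin{itemize}
\item[($*$)] if $p\in\cP_{n,j}$ and $n+j\ge w_0$, then every component of $pt$ of spin greater than $j-r$ lies in $\cP\sigma$.
\end{itemize}
Since $\sigma$ is invariant, the homogeneous matrix polynomials of degree $r$ with property ($*$) form a rotation invariant space $\mathcal T$.

Let $t_0\in\mathcal T$ be a highest weight vector of spin $k$, with $r+k>0$. We claim that $t_0\in\cQ\sigma$. Consider the $\C[\xi]$-module
\[
\mathcal N=\{p\in\cP:\ z^ipt_0\in\cP\sigma\text{ for some }i\ge0\}.
\]
If $p\in\cP_{n,j}$ is a highest weight vector, then $pt_0$ is zero or a highest weight vector of spin $j+k>j-r$. Multiplying $p$ by a power of $z$ we can arrange that $n+j\ge w_0$. So ($*$) shows that $\mathcal N$ contains $\ker\mathsf e$. If $\mathsf e^{i+1}p=0$ with $i\ge1$, then $\mathsf e^ip\in\ker\mathsf e$ and
\[
\mathsf e^i\Big(z^ip-\frac{\xi_3^{\,i}}{i!}\,\mathsf e^ip\Big)=0 .
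\]
Induction on $i$ gives $z^ip\in\mathcal N$, and hence $p\in\mathcal N$. Every $p$ is annihilated by a power of $\mathsf e$, so $\mathcal N=\cP$.

Taking constant rows $p$, we find $i$ and $q\in\cQ$ with $z^it_0=q\sigma$. Then $z^it_0\operatorname{adj}\sigma=q\det\sigma$. By Lemma~\ref{weight}, $z$ does not divide $\det\sigma$. So $z^i$ divides $q$, which proves the claim.

The space $\cQ\sigma$ is rotation invariant. If $r>0$, the claim gives $\mathcal T\subset\cQ\sigma$. The rows of $t$ are reduced, so $t=0$ at every $x$, contrary to the definition of $r$. Hence $r=0$. Since $\cQ\sigma$ contains no nonzero constant matrix, the claim now shows that $\mathcal T$ has no component of positive spin. Thus $t$ is invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the Cauchy data agree. By Proposition~\ref{zero}, $T=g(x)$, and in the same way $T^{-1}=g'(x)$. The values of solutions fill $V$, so $g'g=I$ and $g$ takes values in $G$. In the identity $L_2g=SL_1$ the operator $S$ has order zero, because $L_1$ is elliptic. Call it $h$. Comparing principal symbols gives $h=\sigma_2(\xi)g\sigma_1(\xi)^{-1}$ for all real $\xi\ne0$. So $h$ takes values in $G$ and equals $I$ outside $\Omega$.

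Suppose also that both operators are symmetric, and put $k=g^th$. Then $kL_1=g^tL_2g$ is symmetric, so $kL_1=L_1k^t$. For $u\in\cS(L_1)$, the solution $k^tu$ equals $u$ outside $\Omega$, hence everywhere. Therefore $k=I$.

Conversely, assume \eqref{gauge}. For $u,v\in C_c^\infty(\R^3)$ it gives $\int\cA_2(gu,v)=\int\cA_1(u,h^tv)$. The integrands agree outside $\Omega$. So the identity holds for the integrals over $\Omega$, and by density it then holds for $u,v\in H^{m/2}(\Omega)$. Since $g-I$ and $h-I$ vanish to infinite order on $\partial\Omega$, multiplication by $g$ or $h^t$ does not change traces. Thus $u\mapsto gu$ is a bijection between the solutions of the two systems in $\Omega$, and it preserves Cauchy data.
\end{proof}

\section{Uniqueness for micropolar and strain gradient media}

We extend the coefficients of each medium to $\R^3$, keeping the convex condition \eqref{pos1} or \eqref{pos2}. A tilde denotes the difference between a quantity in the first medium and in the second.

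\subsection{Boundary determination}

We use solutions that oscillate along the boundary, following the method of \cite{KV}; see \cite{NU2} for the Lam\'e system.

Let $(y,t)$ be boundary normal coordinates, with $y\in\partial\Omega$ and $t$ the distance to $\partial\Omega$. On a small boundary patch choose a real function $\theta$ whose surface gradient $e_1(y)$ has unit length. Let $e_3(y)$ be the inner normal, $e_2=e_3\times e_1$ and $\zeta=ie_1-e_3$. Then $\zeta\cdot\zeta=0$ and $\zeta\cdot\bar\zeta=2$. A \emph{profile} of $L$ is a family of functions
\[
U_y(x)=p(y,e_3\cdot x)\,e^{\zeta\cdot x},\qquad\sigma(y,\partial_x)U_y=0,
\]
where $p$ is a polynomial in its second argument with coefficients smooth in $y$.

\begin{lemma}\label{halfspace}
Let $\cA_1,\cA_2$ be real symmetric isotropic elliptic forms with the same Cauchy data, and let $k\ge0$. Write $r=m-|\alpha|-|\beta|$, and suppose that $\tilde A_{\alpha\beta}=O(t^{k-r})$ whenever $r\le k$. Let $\tilde\cA_y$ be the form with coefficients
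\[
\frac{(e_3\cdot x)^{k-r}}{(k-r)!}\,\partial_t^{k-r}\tilde A_{\alpha\beta}(y,0)\quad\text{for }r\le k,\qquad0\quad\text{for }r>k .
\]
Then for all profiles $U$ of $L_2$ and $U'$ of $L_1$, and all $y$ in the patch,
\begin{equation}\label{bdry}
\int_0^\infty\tilde\cA_y\big(U_y,\overline{U'_y}\big)(te_3)\,dt=0 .
\end{equation}
\end{lemma}
\begin{proof}
Symmetry and equality of the Cauchy data give
\begin{equation}\label{ident}
\int_\Omega\tilde\cA(u,v)=0\qquad\text{whenever }L_2u=0\text{ and }L_1v=0\text{ in }\Omega .
\end{equation}
Let $\chi$ be a real test function on the patch. For small $\delta>0$ put
\[
u_\delta=e^{(i\theta(y)-t)/\delta}\sum_{l=0}^{M}\delta^lp_l(y,t/\delta),\qquad p_0=\chi p,
\]
cut off at a fixed small value of $t$. Set $s=t/\delta$ and expand $\delta^mL_2u_\delta$ in powers of $\delta$. The leading term vanishes because $U$ is a profile. The following terms vanish if
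\[
\sigma_2(y,\zeta+e_3\partial_s)\,p_l=f_l ,
\]
where $f_l$ is a polynomial in $s$ determined by $p_0,\dots,p_{l-1}$. By Lemma~\ref{weight}, the determinant of the operator on the left is a nonvanishing function of $y$ times a power of $\partial_s^2-2\partial_s$. This operator has a right inverse on polynomials. Using the adjugate matrix, we obtain polynomials $p_l$ that are smooth in $y$ and supported in $\supp\chi$.

For large $M$, the error $L_2u_\delta$ is smaller than any given power of $\delta$ in any given Sobolev norm. By Malgrange's theorem $L_2$ maps $C^\infty(\overline\Omega)$ onto itself, and this map is open. So we can correct $u_\delta$ to an exact solution by adding a term that is $O(\delta^{k+2})$ in $H^m(\Omega)$.

Construct $u'_\delta$ from $U'$ in the same way. Since $L_1$ is real, we may insert $u_\delta$ and $\overline{u'_\delta}$ in \eqref{ident}. Multiply by $\delta^{m-k-1}$, substitute $t=\delta s$ and let $\delta\to0$. The limit is the integral over $\partial\Omega$ of $\chi^2$ times the left side of \eqref{bdry}. As $\chi$ is arbitrary, \eqref{bdry} follows.
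\end{proof}

To use \eqref{bdry}, fix $y$ and write $t=e_3\cdot x$, $F_0=e^{\zeta\cdot x}$ and
\[
\langle f\rangle_k=\int_0^\infty t^kf(te_3)\,dt\Big/\int_0^\infty t^ke^{-2t}\,dt .
\]
Since $\langle t|F_0|^2\rangle_k=(k+1)/2$ and $\bar\zeta\cdot\nabla t=-1$, we have for $k\ge2$
\begin{equation}\label{mean}
\langle\nabla F\cdot\nabla\bar F_0\rangle_k-2\langle F\bar F_0\rangle_{k-2}=\alpha\qquad\text{if }F=(\alpha t+\beta)F_0 .
\end{equation}
Next, let $b,d$ be square matrices with $b$ invertible, and let $v$ be a vector. A direct computation shows that
\begin{equation}\label{W}
W=\big(t\,v_1\otimes\zeta-(v+v_1)\otimes e_3\big)F_0,\qquad v_1=\tfrac12b^{-1}dv,
\end{equation}
satisfies $b\Delta W+d\nabla\dv W=0$ and $\dv W=vF_0$.

\begin{proposition}\label{jets}
Under the hypotheses of Theorem~\ref{micro} or Theorem~\ref{grad}, the coefficients of $\cA_1-\cA_2$ vanish to infinite order on $\partial\Omega$.
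\end{proposition}
\begin{proof}
\emph{Micropolar media.} Suppose that $\tilde a,\tilde b,\tilde c=O(t^k)$ and $\omega^2\tilde\rho=O(t^{k-2})$. This holds for $k=0$, and we show that it then holds for $k+1$. The terms of $\Gamma_{ij}$ without derivatives do not contribute to $\tilde\cA_y$, since their coefficients are $O(t^k)$. So \eqref{bdry} reads
\[
\big\langle\partial_i\bar U'_i\cdot a'\partial_jU_j+\partial_i\bar U'_j\cdot b'\partial_iU_j+\partial_i\bar U'_j\cdot c'\partial_jU_i\big\rangle_k+\big\langle\bar U'_j\cdot\rho'U_j\big\rangle_{k-2}=0 .
\]
Here $a',b',c'$ are the Taylor coefficients of order $k$ of $\tilde a,\tilde b,\tilde c$. The matrix $\rho'$ is a nonzero multiple of the coefficient of order $k-2$ of $\omega^2\tilde\rho$. For $k<2$ the last term is absent and we put $\rho'=0$.

The fields $v\otimes e_2F_0$ and $v\otimes\zeta F_0$, $v\in\C^2$, are profiles of both media. Pairs of the first kind give $2b'+\rho'=0$. Pairs of the second kind give $4(b'+c')+2\rho'=0$. Hence $c'=0$. In case (i), and also when $k<2$, we have $\rho'=0$ and therefore $b'=0$.

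In case (ii) with $k\ge2$, take $U'=v'\otimes\zeta F_0$, and take $U=W$ from \eqref{W} with $b=b_2$ and $d=a_2+c_2$. The identity becomes
\[
b'\big(\langle\nabla F\cdot\nabla\bar F_0\rangle_k-2\langle F\bar F_0\rangle_{k-2}\big)=0,\qquad F=\bar\zeta_jW_j=(2tv_1+v+v_1)F_0 .
\]
By \eqref{mean}, $b'v_1=0$. By (ii), $v_1$ is arbitrary. So again $b'=\rho'=0$.

Finally, take a profile \eqref{W} for each medium. This gives $a'=0$ and completes the induction.

\emph{Strain gradient media.} Suppose that $\tilde a_i=O(t^k)$ and $\tilde\lambda,\tilde\mu=O(t^{k-2})$. Define $a_i'$ and $\lambda',\mu'$ as above, with $\lambda'=\mu'=0$ for $k<2$. Harmonic fields and divergence-free biharmonic fields are profiles of both media.

Take $U'=e_2F_0$ and $U=e_2f$ with $f=(\alpha t+\beta)F_0$. With $F=\bar\zeta\cdot\nabla f$, identity \eqref{bdry} becomes
\begin{equation}\label{pair}
a_1'\langle\nabla F\cdot\nabla\bar F_0\rangle_k+\mu'\langle F\bar F_0\rangle_{k-2}=0 .
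\end{equation}
Here $F$ ranges over the span of $F_0$ and $tF_0$. The choice $F=F_0$ gives $\mu'=-2a_1'$. This settles the case $k<2$, and for $k\ge2$ we use \eqref{mean}. In both cases $a_1'=\mu'=0$.

Next, $U=U'=te_2F_0$ gives $a_2'=0$, and $U=U'=\zeta F_0$ gives $a_4'=0$. The field $U=(t\zeta-e_3)F_0$ has $\dv U=0$ and $\Delta U=-2\zeta F_0$. Paired with $U'=e_3F_0$, it gives $a_5'=0$.

With $U'=e_3F_0$, what remains is \eqref{pair} with $a_3',\lambda'$ in place of $a_1',\mu'$ and with $F=\dv U$. The profile $U=-e_3F_0$ gives $F=F_0$. For a second choice, take $W$ from \eqref{W} with $v=1$ and the scalars $b,d$ of the second medium. Solve $\Delta U=W$ with $U$ a polynomial in $t$ times $F_0$. Then $U$ is a profile and $\Delta\dv U=F_0$, so $F=(-t/2+\beta)F_0$ for some $\beta$. As before, $a_3'=\lambda'=0$.
\end{proof}

\subsection{Removal of the gauge}

By Proposition~\ref{jets} we may choose the two extensions to be equal outside $\Omega$. Write $L=L^0-\omega^2\rho$, where $L^0$ is the static operator. Theorem~\ref{main} gives $L_1=g^tL_2g$ with $g=I$ outside $\Omega$. Consequently
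\begin{equation}\label{rigid}
L_2^0\big((g-I)Z\big)=\omega^2\big(\rho_2g-(g^t)^{-1}\rho_1\big)Z\qquad\text{if }L_1^0Z=L_2^0Z=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{micro}]
By Schur's lemma, $g$ is a $2\times2$ matrix acting on the first factor of $\C^2\otimes\C^3$. The rigid motions $Z=(p+q\times x,\,q)$ have $\Gamma_{ij}=0$, so \eqref{rigid} applies to them. At a given point they take arbitrary values. Choose $Z$ with $Z_j=\delta_{jk}v$ at that point and take the $j$th component of \eqref{rigid}. We obtain, uniformly on $\overline\Omega$,
\begin{equation}\label{geq}
\big(b_2\Delta g+\omega^2(\rho_2g-(g^t)^{-1}\rho_1)\big)\delta_{jk}+(a_2+c_2)\partial_j\partial_kg=O(|g-I|+|\nabla g|).
\end{equation}

In case (i) the term with $\omega^2$ is $O(|g-I|)$. Take the trace in $j,k$. Since $a_2+3b_2+c_2>0$, we get $|\Delta g|\le C(|g-I|+|\nabla g|)$. By unique continuation, $g=I$.

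In case (ii) take the trace-free part of \eqref{geq}. It gives
\begin{equation}\label{hess}
\sum_{j,k}\big|\partial_j\partial_kg-\tfrac13\delta_{jk}\Delta g\big|^2\le C(|g-I|^2+|\nabla g|^2)\quad\text{on }\R^3 .
\end{equation}
For $\eta=i\xi-(\tau,0,0)$ with $\xi\in\R^3$ we have $|\eta|\ge\tau$ and
\[
\sum_{j,k}\big|\eta_j\eta_k-\tfrac13\delta_{jk}\,\eta\cdot\eta\big|^2=|\eta|^4-\tfrac13|\eta\cdot\eta|^2\ge\tfrac23|\eta|^4 .
\]
Multiply \eqref{hess} by $e^{2\tau x_1}$, integrate, and apply Plancherel's theorem to $e^{\tau x_1}(g-I)$. For large $\tau$ this forces $g=I$.

In both cases $L_1=L_2$. The principal parts give $\tilde b=0$ and $\tilde a+\tilde c=0$. Now apply $L_1-L_2$ to $U_j=(x-x_0)_jv$ and evaluate at $x_0$. There $U=0$ and $\nabla U$ is symmetric, so the terms containing $\epsilon_{ijk}$ vanish. We find $3\nabla\tilde a+\nabla\tilde c=0$. Thus $\tilde a$ is constant, and it is zero because it has compact support. Hence $\tilde c=0$, and finally $\omega^2\tilde\rho=0$.
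\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
Now $g$ is a scalar function without zeros. For a constant vector $Z\ne0$, equation \eqref{rigid} says that $u=(g-1)Z$ solves
\[
L_2^0u-\omega^2\rho(1+g^{-1})u=0 .
\]
This system is isotropic and elliptic, and $u$ has compact support. By Theorem~\ref{ucp}, $g=1$. So $L_1=L_2$, and $\int\tilde\cA(u,v)=0$ for all smooth $u,v$.

Insert $u=pe^{i\xi\cdot x}$ and $v=qe^{i\eta\cdot x}$, where $\xi,\eta\in\R^3$ are linearly independent and $\xi+\eta=-\kappa\ne0$ is fixed. Let hats denote the Fourier transforms at $\kappa$ of the differences of the moduli. If $p=q$ is a unit vector orthogonal to $\xi$ and $\eta$, then
\[
\hat a_1(\xi\cdot\eta)^2+\hat a_2|\xi|^2|\eta|^2-\hat\mu\,\xi\cdot\eta=0 .
\]
The pairs $(\xi\cdot\eta,\,|\xi|^2|\eta|^2)$ cover a nonempty open subset of $\R^2$. Hence $\hat a_1=\hat a_2=\hat\mu=0$. For general $p,q$ there remains
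\begin{multline*}
(\hat a_3\,\xi\cdot\eta-\hat\lambda)(\xi\cdot p)(\eta\cdot q)+\hat a_4(\xi\cdot\eta)(\eta\cdot p)(\xi\cdot q)\\
+\hat a_5\big(|\xi|^2(\eta\cdot p)(\eta\cdot q)+|\eta|^2(\xi\cdot p)(\xi\cdot q)\big)=0 .
\end{multline*}
The four numbers $\xi\cdot p$, $\eta\cdot p$, $\xi\cdot q$, $\eta\cdot q$ can be chosen freely, and $\xi\cdot\eta$ varies over an interval. So $\hat a_3=\hat a_4=\hat a_5=\hat\lambda=0$. Since $\kappa\ne0$ was arbitrary, all seven differences vanish.
\end{proof}

\section{Conclusion}

For smooth isotropic elliptic systems with given Taylor series at the boundary, the only ambiguity in the operator is multiplication by matrix functions that commute with rotations. Whether the coefficients of a particular model are determined is therefore a question about the differential identity \eqref{gauge}. We have answered it for micropolar and strain gradient media. For the micromorphic model we obtain uniqueness up to \eqref{gauge}, and we have not determined which gauges preserve that model.

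Our proofs use data on the whole boundary and many derivatives of the coefficients, and they give no stability estimate. A natural next question is whether Proposition~\ref{prolong} can be combined with the local arguments of \cite{O2}, \cite{CFKU} to handle measurements on an arbitrary part of the boundary.

\end{document}
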